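# Finding bicliques beyond the Kővári–Sós–Turán threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $p\in(0,1)$, we give a deterministic linear-time algorithm which, in any large $n$-vertex graph of density $p$, finds a $K_{t,t}$ with
$$t\ge \log_{1/p}n+c_p(\log\log n)^2,\qquad c_p>0.$$
Bicliques of this size were not previously known to exist: the best bound, due to Mubayi and to Person, was $\log_{1/p}n-O_p(1)$. As a consequence, the diagonal bipartite Ramsey number is at most $2^t\,t^{-c\log t}$. This improves the best known bound $O(2^t)$ by a superpolynomial factor.

## 1. Introduction

A graph with $n$ vertices and $m$ edges has *density* $p=2m/n^2$. A bipartite graph with sides $A,B$ has density $e(A,B)/(|A||B|)$. How large a balanced biclique $K_{t,t}$ does density $p$ force, and how quickly can one be found?

### Previous results

**Algorithms.** Mubayi and Turán [11] find a $K_{t,t}$ with
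$$t=\left\lfloor \frac{\ln(n/2)}{\ln(4e/p)}\right\rfloor$$
in time $O(n^{2.42})$. An earlier algorithm for bicliques of logarithmic size is due to Feder and Motwani [4]. Krapivin, Przybocki, Sanhueza-Matamala and Subercaseaux [9] obtain $t=(1-o(1))\,p\log_2 n/h_2(p)$ when $\min(p,1-p)=n^{-o(1)}$, where $h_2$ is the binary entropy. Their algorithm takes deterministic time $O(m)$ or randomized time $n^{1+o(1)}$.

**Existence.** Consider bipartite graphs of fixed density $p$ with $n$ vertices on each side. The argument of Kővári, Sós and Turán [8] gives a $K_{t,t}$ when $n$ is of order $tp^{-t}$. In September 2026, Mubayi [10] showed that $n\ge 2^{41}[p(1-p)]^{-20}p^{-t}$ suffices. Independently, Person [12] showed that $n\ge128p^{-t}$ suffices for $p\le 1/2$.

**Ramsey numbers.** Let $b_q(t)$ be the least $n$ such that every $q$-colouring of the edges of $K_{n,n}$ has a monochromatic $K_{t,t}$. Conlon [3], building on Füredi [6], proved $b_2(t)\le(2+o(1))2^t\log_2t$. The results of [10, 12] give $b_2(t)=O(2^t)$, and [12] gives $b_q(t)\le128q^t$. To my knowledge these are the best upper bounds. The best lower bound for $b_2(t)$ has order $t2^{t/2}$ [7].

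### New results

**Theorem 1.** There are absolute constants $\varepsilon>0$ and $n_0$, and a deterministic algorithm, with the following property. The input is a graph with $n\ge n_0$ vertices and $m$ edges, given by adjacency lists, whose density satisfies $\min(p,1-p)\ge(\ln n)^{-\varepsilon}$. In time $O(m)$ the algorithm finds a $K_{t,t}$ with
$$t=\left\lfloor \frac{1}{\ln(1/p)}\left(\ln n+\frac{(\ln\ln n)^2}{10^5\,\ln(e/p)}\right)\right\rfloor .$$

At density $1/2$ the bounds compare as follows.

| Source | Guaranteed $t$ | Deterministic time |
|---|---|---|
| Mubayi–Turán [11] | about $0.225\log_2 n$ | $O(n^{2.42})$ |
| Krapivin et al. [9] | $(1/2-o(1))\log_2n$ | $O(m)$ |
| Kővári–Sós–Turán [8] | $\log_2n-\log_2\log_2n-O(1)$ | existence result |
| Mubayi [10], Person [12] | $\log_2n-O(1)$ | existence result |
| **Theorem 1** | $\log_2n+\Omega((\log\log n)^2)$ | $O(m)$ |

The leading term can be reached by a routine greedy algorithm. The main contribution is the positive, unbounded second term, which comes from the following extremal theorem.

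**Theorem 2.** There is an absolute constant $C$ with the following property. Let $0<p<1$, let $t$ be a positive integer, and put $h=\ln(1/p)$ and $L=\ln(ht)$. Suppose that $L\ge C(1+h)$ and
$$n\ \ge\ t\,p^{-t}\exp\left(-\frac{L^2}{3000(1+h)}\right).$$
Then every bipartite graph with $n$ vertices on each side and density at least $p$ contains $K_{t,t}$.

For fixed $p$ and large $t$, it therefore suffices that $n\ge p^{-t}\,t^{-c_p\ln t}$, for some $c_p>0$.

**Corollary 3.** There is an absolute constant $C'$ such that, for all $q\ge2$ and $t\ge q^{C'}$,
$$b_q(t)\le q^t\exp\left(-\frac{(\ln t)^2}{10^5\ln q}\right).$$

Theorem 2 also applies as $p\to1$. A *bihole* of size $t$ in a bipartite graph is an independent set with $t$ vertices on each side. An $n\times n$ bipartite graph of large average degree $d$ is known to have a bihole of size $(1-o(1))\frac nd\ln d$ when $n$ is large [2]; see also [1]. We obtain a positive second-order term.

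**Corollary 4.** If $d$ is sufficiently large and $n\ge d\ln d$, then every $n\times n$ bipartite graph of average degree $d$ has a bihole of size at least
$$\frac nd\left(\ln d+10^{-4}(\ln\ln d)^2\right).$$

The constants have not been optimized. We do not improve the base $2$ in the bound on $b_2(t)$, and we make no claim about the Zarankiewicz problem for fixed $t$.

### Method

Suppose that a graph with sides $A,B$ has no $K_{t,t}$. As in [3, 12], we first choose all but a few of the $t$ vertices needed in $A$. We do this by dependent random choice (see the survey [5]). The chosen vertices are then complete to a set $U\subseteq B$ in which *every* $\tau$-subset has many common neighbours, where $\tau$ is slightly less than $t$. The absence of $K_{t,t}$ also gives upper bounds on common neighbourhoods.

The new step combines these lower and upper bounds. For fixed $p$ and a suitable range of $u$, every $T\subseteq U$ of size $\tau+u$ has a subset of size $\tau+\Omega(u)$ in which many vertices of $A$ have only $O(u/\log t)$ non-neighbours. We can therefore add $\Omega(\log t)$ vertices to the biclique and discard their non-neighbours, while $u$ shrinks by only a constant factor.

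Both bounds are inherited by subsets of $T$, so the step can be repeated $\Omega(\log t)$ times. This gains $\Omega(\log^2t)$ vertices.

Vertices with few non-neighbours in a random set were used, in complementary form, in [1]. The averaging in Section 2 is also akin to the Hamming and Elias–Bassalygo arguments in coding theory.

### Notation

For a set $R$ contained in one side of a bipartite graph, $N(R)$ is its common neighbourhood. We twice use the following fact: if $0<\theta<1$ and $\beta>0$, then
$$\alpha\ge\theta\beta\ \text{ and }\ 0\le j\le\theta\beta/2\quad\Longrightarrow\quad\frac{\alpha-j}{\beta-j}\ge\theta^2. \tag{1}$$
Indeed, $\alpha-j-\theta^2(\beta-j)\ge(1-\theta)\bigl(\theta\beta-(1+\theta)j\bigr)\ge0$.

## 2. The extension lemma

**Lemma 5.** Consider a bipartite graph with sides $A,B$. Let $0<\rho<1$, and let $t,\tau,\sigma,u,v,J$ be positive integers with $\sigma<\tau$ and
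$$J\le v,\qquad \sigma+v\le\rho^2u/2,\qquad(\tau/u)^J\ge\rho^{-4v}. \tag{2}$$
Let $T\subseteq B$ have size $\tau+u$, and suppose that

* **(a)** every $\tau$-subset of $T$ has at least $2t$ common neighbours;
* **(b)** every $(\tau-\sigma)$-subset of $T$ has at most $t\rho^{-2\sigma}$ common neighbours.

Then there is $T'\subseteq T$ of size $\tau+v$ such that at least $t$ vertices of $A$ each have at most $J$ non-neighbours in $T'$.

*Proof.* For $x\in A$, let $w_j(x)$ be the probability that $x$ is adjacent to every vertex of a uniformly random $j$-subset of $T$. By (a) and (b),
$$\sum_{x\in A}w_\tau(x)\ge2t,\qquad\sum_{x\in A}w_{\tau-\sigma}(x)\le t\rho^{-2\sigma}. \tag{3}$$

If $w_\tau(x)>0$, then $x$ has $\tau+y$ neighbours in $T$, for some $y=y(x)$ with $0\le y\le u$. Call such a vertex *heavy* if $y+\sigma\ge\rho^2(u+\sigma)$, and *light* otherwise. For a light vertex,
$$\frac{w_\tau(x)}{w_{\tau-\sigma}(x)}=\prod_{i=1}^{\sigma}\frac{y+i}{u+i}\le\left(\frac{y+\sigma}{u+\sigma}\right)^{\sigma}\le\rho^{2\sigma}.$$
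So the light vertices contribute at most $t$ to the first sum in (3). Hence
$$\sum_{x\text{ heavy}}w_\tau(x)\ge t. \tag{4}$$

Let $T'$ be a uniformly random $(\tau+v)$-subset of $T$. Fix a heavy vertex $x$. We claim that
$$\Pr[x\text{ has at most }J\text{ non-neighbours in }T']\ge w_\tau(x). \tag{5}$$

The vertex $x$ has $u-y$ non-neighbours in $T$. If $u-y\le J$, the probability in (5) is $1$, so assume $u-y>J$. Apply (1) with $\theta=\rho^2$, $\alpha=y+\sigma$, $\beta=u+\sigma$ and $j=\sigma+i$. By the second condition in (2), this gives
$$\frac{y-i}{u-i}\ge\rho^4\qquad(0\le i\le v).$$

Draw the elements of $T'$ one at a time. All placements of $J$ non-neighbours among the $\tau+v$ draws are equally likely. The probability of exactly $J$ non-neighbours is therefore
$$\binom{\tau+v}{J}\,w_\tau(x)\prod_{i=0}^{v-J-1}\frac{y-i}{u-i}\ \prod_{i=0}^{J-1}\frac{u-y-i}{u-v+J-i}.$$
The first product is at least $\rho^{4v}$. The second is at least $J!/u^J$, because $u-y>J$ and every denominator lies in $[1,u]$. Also $\binom{\tau+v}{J}J!\ge\tau^J$, because $J\le v$. So the probability is at least
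$$w_\tau(x)\,\rho^{4v}(\tau/u)^J\ge w_\tau(x),$$
which proves (5).

By (4) and (5), the expected number of vertices with at most $J$ non-neighbours in $T'$ is at least $t$. Some choice of $T'$ attains this. ∎

## 3. Proof of Theorem 2

Let $G$ have sides $A_0,B$ of size $n$ and density at least $p$. Suppose for a contradiction that $G$ has no $K_{t,t}$.

We take $C$ sufficiently large. Thus $L$ is large and $h/L$ is small, uniformly in $p$. Put
$$\Lambda=ht=e^L,\qquad\Gamma=\frac{L^2}{3000(1+h)},$$
so that $n\ge te^{\Lambda-\Gamma}$. Define
$$k=\left\lceil\frac{\Gamma+2}{h}\right\rceil,\qquad s=t-k,\qquad\sigma=\left\lceil\frac{L^2}{h}\right\rceil,\qquad\tau=t-\sigma.$$

We record three estimates. Since $\Gamma\le\Lambda/2$ and $p\ge e^{-L}$,
$$n/t\ge e^{\Lambda/2},\qquad p^2n\ge8\Lambda t. \tag{6}$$
Since $\Gamma\ge C^2(1+h)/3000$,
$$hk\le\Gamma+2+h\le\tfrac43\Gamma,\qquad h(s-\tau)=h(\sigma-k)\ge L^2/2. \tag{7}$$
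Since $\sigma\le2L^2/h$,
$$\sigma/t\le2L^2e^{-L}\le1/4. \tag{8}$$
In particular, $\sigma<t/2\le\tau<s<t$.

### Step 1: remove vertices of small degree

Let $A$ be the set of vertices of $A_0$ with degree at least $p^2n$, and let $a=|A|$. From $pn^2\le an+(n-a)p^2n$ we get
$$a\ge\frac{pn}{1+p}\ge\frac{pn}{2}.$$
The removed vertices have degree less than $pn$, so the graph between $A$ and $B$ still has density at least $p$. We work in this graph from now on.

### Step 2: an upper bound on common neighbourhoods

Let $R\subseteq B$ have size $j<t$. Every vertex of $N(R)$ has at least $p^2n-j$ neighbours in $B\setminus R$. By averaging, some $z\in B\setminus R$ satisfies
$$|N(R\cup\{z\})|\ge\frac{p^2n-j}{n-j}\,|N(R)|\ge p^4|N(R)|.$$
The last inequality is (1) with $\theta=p^2$, which applies by (6).

Start with any set of size $\tau-\sigma=t-2\sigma$ and repeat this $2\sigma$ times. The resulting $t$-set has fewer than $t$ common neighbours. Hence
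$$|N(R)|\le tp^{-8\sigma}\qquad\text{for every }R\subseteq B\text{ with }|R|=\tau-\sigma. \tag{9}$$

### Step 3: dependent random choice

Let $S$ be a uniformly random $s$-subset of $A$. By (6), $pa\ge4\Lambda t$, and in particular $a\ge 2s$. Writing $\xi_+=\max(\xi,0)$, convexity gives
$$\mathbb E|N(S)|=\sum_{z\in B}\frac{\binom{\deg z}{s}}{\binom as}\ge\sum_{z\in B}\left(\frac{(\deg z-s)_+}{a-s}\right)^s\ge n\left(\frac{pa-s}{a-s}\right)^s.$$
We have
$$\frac{pa-s}{a-s}=p\left(1-\frac{(1-p)s}{p(a-s)}\right),\qquad\frac{(1-p)s^2}{p(a-s)}\le\frac{2ht^2}{pa}\le\frac12,$$
where we used $1-p\le h$. Bernoulli's inequality now gives
$$\mathbb E|N(S)|\ge\tfrac12np^s\ge\tfrac12te^{hk-\Gamma}\ge\tfrac12e^2t\ge3t.$$

Call a $\tau$-subset of $B$ *bad* if it has fewer than $2t$ common neighbours. A given bad set lies in $N(S)$ with probability at most $(2t/a)^s$. So the expected number of bad sets in $N(S)$ is at most
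$$\binom n\tau\left(\frac{4t}{pn}\right)^s\le\left(\frac{2en}{t}\right)^\tau\left(\frac{4t}{pn}\right)^s\le\left(\frac{8e}{p}\right)^t\left(\frac nt\right)^{-(s-\tau)}.$$
By (6) and (7), this is at most $\exp\bigl(t(4+h)-tL^2/4\bigr)\le1$.

Fix $S$ for which $|N(S)|$ minus the number of bad sets in $N(S)$ is at least $3t-1$. Delete one vertex from each of these bad sets. This leaves a set $U\subseteq N(S)$ with $|U|\ge2t$ and
$$|N(R)|\ge2t\qquad\text{for every }R\subseteq U\text{ with }|R|=\tau. \tag{10}$$

### Step 4: add the missing $k$ vertices

Set
$$K=\lceil6p^{-8}\rceil,\qquad\ell=\left\lfloor\frac{L}{32(1+h)}\right\rfloor,\qquad r=\left\lfloor\frac{L}{65h}\right\rfloor,\qquad u_j=\sigma K^{\ell-j}\quad(0\le j\le\ell).$$
We will perform $\ell$ rounds, adding up to $r$ vertices in each. Since $C$ is large, (7) gives
$$\ell r\ge\frac{L}{33(1+h)}\cdot\frac{L}{66h}\ge\frac{4\Gamma}{3h}\ge k. \tag{11}$$
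Also $K\le7p^{-8}\le e^{8(1+h)}$, so $K^\ell\le e^{L/4}$. By (8),
$$\frac{\tau}{u_j}\ge\frac{t}{2\sigma e^{L/4}}\ge\frac{e^{3L/4}}{4L^2}\ge e^{L/2}\qquad(0\le j\le\ell). \tag{12}$$

**Claim.** For each $0\le j\le\ell$ there are $S_j\subseteq A$ and $T_j\subseteq U\cap N(S_j)$ with
$$|S_j|=\min(t,s+jr),\qquad|T_j|=\tau+u_j.$$

For $j=0$, take $S_0=S$ and any $T_0\subseteq U$ of size $\tau+u_0$. This is possible because $\tau+u_0\le2t$ by (12).

For $j\ge1$, we apply Lemma 5 to $T_{j-1}$ with
$$\rho=p^4,\qquad u=u_{j-1}=Ku_j,\qquad v=2u_j,\qquad J=\lceil64hu_j/L\rceil.$$
Hypotheses (a) and (b) follow from (10) and (9). The three conditions in (2) hold as follows.

* Since $hu_j\ge h\sigma\ge L$, we have $J\le65hu_j/L$. Hence $rJ\le u_j$, and in particular $J\le v$.
* We have $\sigma+v\le3u_j\le p^8Ku_j/2=\rho^2u/2$.
* By (12), $(\tau/u)^J\ge e^{LJ/2}\ge e^{32hu_j}=\rho^{-4v}$.

We obtain $T'\subseteq T_{j-1}$ of size $\tau+2u_j$, and at least $t$ vertices of $A$ with at most $J$ non-neighbours in $T'$. At least $t-|S_{j-1}|$ of these vertices lie outside $S_{j-1}$. Add $\min(r,t-|S_{j-1}|)$ of them to $S_{j-1}$ to form $S_j$.

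Delete the non-neighbours of the added vertices from $T'$. At most $rJ\le u_j$ vertices are deleted, so at least $\tau+u_j$ remain. Take any $\tau+u_j$ of them as $T_j$. This proves the claim.

By (11), $|S_\ell|=t$. Also $|T_\ell|=\tau+\sigma=t$. So $S_\ell$ and $T_\ell$ form a $K_{t,t}$, a contradiction. ∎

## 4. The algorithm

We choose almost all of the biclique greedily. Theorem 2 guarantees that the rest lies in a subgraph small enough for exhaustive search. We use the word-RAM model and, as usual, disregard the cost of evaluating the few numerical parameters, such as $t$.

The following lemma is a form of the standard greedy argument; compare [4].

**Lemma 6.** Let $s\ge2$ be an integer. Let $H$ be a bipartite graph with sides $X,Y$ and density at least $\beta$, where $\beta|X|\ge4s^2$. In deterministic time $O(e(H)+s^2|X|+|Y|)$ one can find $S\subseteq X$ and $Y'\subseteq N(S)$ such that

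* $|S|=s$ and $|Y'|\ge\beta^s|Y|/8$;
* every vertex of $Y'$ has at least $(1-2/s)\beta|X|$ neighbours in $X\setminus S$.

*Proof.* Let $f(\xi)$ be the fraction of vertices of $Y$ with degree at least $\xi|X|$, and put $\beta_0=(1-1/s)\beta$. Then
$$\int_{\beta_0}^\infty f(\xi)\,d\xi\ge\beta-\beta_0=\int_{\beta_0}^\infty(\beta_0/\xi)^s\,d\xi.$$
So some $\xi\ge\beta_0$ satisfies $f(\xi)\xi^s\ge\beta_0^s\ge\beta^s/4$. Rounding up, we may assume that $\xi|X|$ is an integer. We find such a $\xi$ by maximizing $f(\xi)\xi^s$ over these at most $|X|$ candidates. Given the degree histogram, each candidate takes $O(s^2)$ word operations.

Start with $S=\emptyset$, and let $Y'$ be the set of vertices of $Y$ with degree at least $\xi|X|$. Repeat the following $s$ times: add to $S$ a vertex of $X\setminus S$ with the most neighbours in $Y'$, and delete its non-neighbours from $Y'$.

Every vertex of $Y'$ always has at least $\xi|X|-s\ge(1-2/s)\beta|X|$ neighbours outside $S$. By averaging, each step keeps at least a fraction $\xi-s/|X|$ of $Y'$. Since $\xi|X|\ge2s^2$, Bernoulli's inequality shows that at the end
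$$|Y'|\ge|Y|f(\xi)\xi^s\left(1-\frac{s^2}{\xi|X|}\right)\ge\beta^s|Y|/8.$$

Maintain the number of neighbours in $Y'$ of each vertex of $X$. Each vertex of $Y$ is deleted at most once, so all updates cost $O(e(H)+|Y|)$. The selections cost $O(s|X|)$. ∎

Given an $n$-vertex graph $G$ of density $p$, take two copies $A,B$ of its vertex set. Join $x\in A$ to $y\in B$ when $xy\in E(G)$. This bipartite graph has density $p$. Since $G$ has no loops, each of its copies of $K_{t,t}$ gives a $K_{t,t}$ in $G$.

*Remark.* Lemma 6 with $s=t\ge2$ finds a $K_{t,t}$ in time $O(m)$ whenever $np^t\ge8t$ and $pn\ge4t^2$. The value of $t$ in [11] satisfies $np^t\ge2(4e)^t$, which implies both conditions. So the guarantee of [11] is met in linear time also at densities outside the range of Theorem 1.

### Proof of Theorem 1

Let $\varepsilon=\min(10^{-6},1/(10C))$, with $C$ as in Theorem 2, and let $n$ be large. Put
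$$h=\ln(1/p),\qquad\lambda=\ln\ln n,\qquad\gamma=\frac{\lambda^2}{10^5(1+h)},$$
so that $t=\lfloor(\ln n+\gamma)/h\rfloor$. The hypothesis on $p$ gives $(\ln n)^{-\varepsilon}\le h\le\varepsilon\lambda$. Consequently
$$2\lambda\le\gamma\le\lambda^2,\qquad(\ln n)^{0.99}\le t\le(\ln n)^{1.01},\qquad e^{-\gamma}\le np^t\le1/p.$$

Define
$$t_1=\lceil t^{1/3}\rceil,\qquad s=t-t_1,\qquad n_1=\lfloor np^s/256\rfloor.$$
Then
$$t_1\le(\ln n)^{0.34},\qquad ht_1\ge(\ln n)^{0.3},\qquad\frac{p^{-t_1}e^{-\gamma}}{512}\le n_1\le p^{-t_1-1}. \tag{13}$$
In particular, $pn\ge pn_1\ge8t^2$.

The algorithm has three stages.

1. Apply Lemma 6 with $X=A$, $Y=B$ and $\beta=p$. This gives an $s$-set $S\subseteq A$ and a set $B'\subseteq N(S)$ of size at least $np^s/8\ge n_1+s$. Shrink $B'$ to exactly $n_1+s$ vertices. By the degree guarantee, the density between $B'$ and $A\setminus S$ is at least $(1-2/s)p$.

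2. Apply Lemma 6 with $X=B'$, $Y=A\setminus S$ and $\beta=(1-2/s)p$. This is allowed because $\beta|B'|\ge pn_1/2\ge4s^2$. We obtain an $s$-set $T\subseteq B'$ and a set $A_1\subseteq N(T)\setminus S$ with
$$|A_1|\ge\tfrac18(n-s)(1-2/s)^sp^s\ge np^s/256\ge n_1.$$
Shrink $A_1$ to exactly $n_1$ vertices, and put $B_1=B'\setminus T$.

3. Examine all $t_1$-subsets $S_1$ of $A_1$ until one has at least $t_1$ common neighbours in $B_1$. Let $T_1$ consist of $t_1$ of these neighbours. Output $(S\cup S_1,\ T\cup T_1)$.

**Correctness.** The set $S$ is complete to $T\cup B_1$, and $T$ is complete to $A_1$. So the output is a $K_{t,t}$ provided that stage 3 succeeds.

We have $|A_1|=|B_1|=n_1$. By the degree guarantee in stage 2, the density between these sets is at least $p_1=(1-2/s)^2p$. Put $h_1=\ln(1/p_1)$ and $L_1=\ln(h_1t_1)$. Then $h\le h_1\le h+5/s$, so
$$1+h_1\le2(1+h),\qquad p_1^{-t_1}\le2p^{-t_1},\qquad L_1\ge0.3\lambda\ge C(1+h_1).$$
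The last inequality uses $h\le\lambda/(10C)$. The side size that Theorem 2 requires for $(p_1,t_1)$ is
$$t_1p_1^{-t_1}\exp\left(-\frac{L_1^2}{3000(1+h_1)}\right)\le2t_1p^{-t_1}e^{-3\gamma/2}\le n_1.$$
Here we used (13) and $e^{\gamma/2}\ge\ln n\ge1024t_1$. Hence there is a $K_{t_1,t_1}$ between $A_1$ and $B_1$, and stage 3 succeeds.

**Running time.** Stages 1 and 2, including construction of the subgraphs, take time $O(m+t^2n)=O(m)$. By (13), stage 3 takes time
$$O\bigl(t_1n_1^{t_1+1}\bigr)=O\bigl(t_1e^{h(t_1+1)^2}\bigr)=\exp\bigl(O(\lambda(\ln n)^{0.68})\bigr)=n^{o(1)}.$$
The total is $O(m)$. ∎

## 5. Proofs of the corollaries

**Proof of Corollary 3.** Some colour has density at least $p=1/q$. Here $h=\ln q$ and $1+h\le3h$. If $C'$ is large and $t\ge q^{C'}$, then $L\ge\frac12\ln t\ge C(1+h)$. Allowing a factor $2$ for rounding, Theorem 2 gives
$$b_q(t)\le2tq^t\exp\left(-\frac{(\ln t)^2}{36000\ln q}\right).$$
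Since $\ln(2t)\le(2/C')(\ln t)^2/\ln q$, the stated bound follows for large $C'$. ∎

**Proof of Corollary 4.** The bipartite complement has density $p=1-d/n$. For large $d$ and $n\ge d\ln d$,
$$\frac dn\le h\le\frac dn\left(1+\frac2{\ln d}\right)\le1.$$
Put $\mu=\ln\ln d$ and $t=\lceil\frac nd(\ln d+10^{-4}\mu^2)\rceil$. Then $t\le2n\ln d/d$ and
$$\ln d\le ht\le\ln d+10^{-4}\mu^2+5.$$
Thus, for large $d$, we have $L\ge\mu\ge C(1+h)$ and
$$tp^{-t}\exp\left(-\frac{L^2}{3000(1+h)}\right)\le2n\exp\left(\mu+5+\frac{\mu^2}{10^4}-\frac{\mu^2}{6000}\right)\le n.$$
Theorem 2 gives a $K_{t,t}$ in the complement, which is the required bihole. ∎
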